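# Traveling bore waves over a horizontal bed for the free boundary Navier–Stokes equations at every Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the classical bore of Bélanger and Rayleigh as a smooth solution of the two-dimensional free boundary incompressible Navier–Stokes equations. It advances into still water over a horizontal frictionless bed, under vertical gravity alone. A bore exists whenever the Froude and Reynolds numbers satisfy $1<\mathrm{Fr}\le 1+c(1+\mathrm{Re}^{-1})$, where $c>0$ is an absolute constant. Thus weak bores exist at every Reynolds number, and bores of any depth ratio exist at small Reynolds number. For $\mathrm{Re}\le1$ the bores are monotone. For large $\mathrm{Re}$ they are undular, with at least a constant times $\mathrm{Re}\sqrt{\mathrm{Fr}-1}$ crests, and their leading wave converges to the exact Euler solitary wave as $\mathrm{Re}\to\infty$. The proof combines a linear theory that is uniform in the viscosity with exact conservation laws and a shooting argument.

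## 1. Introduction

The oldest model of a bore is a step in depth advancing over a level bed. Conservation of mass and momentum ties the two depths to the speed of the step through Bélanger's relation. Rayleigh [R] observed that such a step loses energy at a definite rate, so no smooth inviscid flow can realize it. Favre's experiments [F] then showed that the front of a weak bore is followed by a long train of undulations. Benjamin and Lighthill [BL] explained this train as the effect of weak dissipation on steady water waves. Their picture has been developed extensively through model equations, but to our knowledge it has not been derived from the equations of viscous flow.

Stevenson and Tice [ST] recently gave the first construction of Navier–Stokes bores. Their fluid lies on an incline, the bed exerts friction, and the physical parameters are scaled with a vanishing depth. Their end states are determined by the balance between friction and downslope gravity. They asked whether vertical gravity alone can sustain a bore.

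In this paper we show that it can if and only if the bed is frictionless. The solutions we find are Rayleigh's bores, and our construction is uniform in the viscosity. We can therefore follow them from monotone viscous shocks to undular bores and on to the inviscid limit.

### 1.1. Bores over a horizontal bed

We work in the frame of the wave. The fluid occupies $\{0<y<h(x)\}$ and has unit density, velocity $v=(u,w)$, and pressure $p$. Its stress is $\mathbb T=-p\,\mathrm{Id}+\nu\mathbb Dv$, where $\mathbb Dv=\nabla v+\nabla v^{\mathrm t}$. The equations are
$$
\begin{cases}
v\cdot\nabla v=\nabla\cdot\mathbb T-ge_2,\quad \nabla\cdot v=0&\text{for }0<y<h,\\
w=uh',\quad \mathbb T(-h',1)=0&\text{on }y=h,\\
w=0,\quad u_y=0&\text{on }y=0.
\end{cases}\tag{1.1}
$$
This is the system of [ST] without inclination, friction, or surface tension. We choose units in which the oncoming stream has depth and speed one, so that $g=\mathrm{Fr}^{-2}$ and $\nu=\mathrm{Re}^{-1}$. The system is Galilean invariant, and in the frame of the oncoming fluid the wave advances into still water.

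**Definition 1 (Bores).** A *bore* is a smooth solution of (1.1), with bounded derivatives and $\inf h>0$, that converges with all derivatives to the uniform streams $(h,v)=(1,e_1)$ as $x\to-\infty$ and $(h,v)=(H,e_1/H)$ as $x\to+\infty$, where $H\ne1$.

The conservation laws of Section 2.1 force the relations of Bélanger and Rayleigh:
$$
gH(H+1)=2,\qquad \frac\nu2\iint|\mathbb Dv|^2=\frac{g(H-1)^3}{4H}.\tag{1.2}
$$
In particular $H>1$. We take $\nu$ and $\eta=H-1$ as parameters and define $g$ by (1.2). Then $\eta/2\le\mathrm{Fr}-1\le\eta$. We also set
$$
\Phi(h)=\Big(1+\frac g2\Big)h-1-\frac g2h^3=\frac{(h-1)(H-h)(h+H+1)}{H(H+1)}.
$$

### 1.2. Survey of previous work

Viscous undular bores were studied by asymptotic methods by Chester [C], Johnson [J], Byatt-Smith [By], and El, Grimshaw, and Kamchatnov [EGK]. Rigorous existence results concern model equations. Examples are the work of Bona and Schonbek [BS] on the KdV–Burgers equation and that of Brudvik-Lindner, Mitsotakis, and Tzavaras [BMT] on a Boussinesq system.

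For the free boundary Navier–Stokes equations, traveling waves generated by external forcing were constructed by Leoni and Tice [LT] and, at large amplitude, by Banihashemi and Nguyen [BN]. Periodic waves driven by downslope gravity were obtained by Pukhnachev [P] and by Abraham and Wheeler [AW]. The closest result to ours is [ST]. Its reduced equation has since been extended to include capillarity by Meng and Tice [MT].

None of these Navier–Stokes results produces an unforced wave over a horizontal bed or follows one to the inviscid limit. For the initial value problem, that limit was established on finite time intervals by Masmoudi and Rousset [MR].

### 1.3. Statement of the main results and discussion

The following results are proved in Section 5.3.

**Theorem 2 (Existence).** *There are absolute constants $c_0,C>0$ such that, for all $\nu>0$ and $0<\eta\le c_0(1+\nu)$, system (1.1) has a bore with $H=1+\eta$. It satisfies $u>0$ and*
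$$
C^{-1}\le h\le1+C\eta,\qquad |h'|+|hv-e_1|\le C\eta/(1+\nu).
$$

**Theorem 3 (Shape).** *There is an absolute constant $c_1>0$ such that the following hold for the bores of Theorem 2.*

1. *If $\nu\ge1$, then $h'>0$. Moreover $4\nu h'=(1+o(1))\Phi(h)$, uniformly in $x$, as $\eta/\nu\to0$.*
2. *Let $\eta\to0$ and $\nu/\sqrt\eta\to\mu\in(0,\infty)$. After translation, $\eta^{-1}(h(X/\sqrt\eta)-1)$ converges uniformly on $\mathbb R$ to the KdV–Burgers front*
$$
\tfrac13f''+4\mu f'=\tfrac32f(1-f),\qquad f(-\infty)=0,\quad f(+\infty)=1.\tag{1.3}
$$
3. *If $\eta\le c_1$ and $\nu\le c_1\sqrt\eta$, then there are points $x_1<\dots<x_{2N}$, with $N\ge c_1\sqrt\eta/\nu$, at which alternately $h>H+\eta/4$ and $h<H-\eta/4$.*
4. *Fix $\eta\le c_1$, and translate each bore so that $x=0$ is the first point where $h=1+\eta/4$. As $\nu\to0$, the bores converge to the irrotational Euler solitary wave of depth one and Froude number $\mathrm{Fr}$. The surfaces converge in $C^2_{\mathrm{loc}}$, and the velocities converge locally uniformly in streamline coordinates.*

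**Proposition 4 (Friction excludes bores).** *Let $g>0$, and replace $u_y=0$ in (1.1) by $\nu u_y=\mathsf a(u-u_b)$. Here $u_b$ is the velocity of the bed in the moving frame and $0<\mathsf a\le\infty$, with $\mathsf a=\infty$ meaning no slip. Then no smooth solution converges, with its derivatives, to parallel flows of distinct depths as $x\to\pm\infty$.*

Theorem 2 and Proposition 4 together answer the question of [ST]. The front (1.3) is monotone exactly when $\mu^2\ge1/8$ [BS], so in the limit of the second item undulations appear at $\mathrm{Re}^2(\mathrm{Fr}-1)=6$. The last two items confirm the Benjamin–Lighthill picture of a solitary wave leading a long train of undulations. We make no claim about uniqueness, dynamical stability, or the best value of $c_0$.

The main difficulty is uniformity as $\nu\to0$. A boundary layer forms at the surface, and the transition region has length at least of order $1/\nu$. The linearized problem has vorticity modes $e^{\lambda x}$ with $\lambda\approx-\nu\pi^2j^2$, so the spectral gap needed for a finite-dimensional reduction closes. Moreover, when $\nu$ is much smaller than $\eta$, the damping in (1.3) is weaker than the error in the approximation. We therefore do not perturb a model orbit, as [ST] does. The argument has three parts.

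First, the linearized operator is invertible on a fixed line $\operatorname{Re}\lambda=\gamma>0$, uniformly in $\nu$, and all the slow modes lie to its left. A truncated problem can then be solved from upstream to downstream, like an initial value problem. We borrow the truncation and the exponential weights from center manifold theory, in particular from Mielke [M].

Second, the exact identities for flow force and energy flux trap the solution far inside the region where the truncation is inactive. We measure lengths in units of the local depth, so that the depth ratio need not be close to one.

Third, we start from a uniform stream of depth $a\in[1,H]$ and use a localized force to give it the flow force of the bore. The set of $a$ for which the flow converges to depth $H$ is open, contains $H$, and omits $1$. A bore appears as a limit of translates when $a$ approaches the boundary of this set. This is a shooting argument in the spirit of Ważewski's principle.

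### 1.4. Notation conventions

Constants in $\lesssim$, $\approx$, and $O(\cdot)$ are absolute unless a subscript indicates otherwise. In particular, they do not depend on $\nu$ or $H$. We write
$$
\nu_0=\frac1{1+\nu},\qquad\nu_1=\frac\nu{1+\nu},\qquad\tau=\nu_0\eta .
$$
On the strip $\Sigma=\mathbb R\times(0,1)$, with coordinates $(\xi,s)$, the space $H^{j,l}$ has norm $\|f\|_{j,l}^2=\sum_{i\le j}\|\partial_\xi^if\|^2_{H^l(\Sigma)}$. An unadorned $\|\cdot\|$ is the norm of $L^2(0,1)$.

## 2. Conservation laws and flattening

### 2.1. Flow force and energy flux

For the shooting argument we add a compactly supported force $\mathsf f(x)e_1$ to the momentum equation. All flows have flux $\int_0^hu\,dy=1$. The flow force and energy flux are
$$
S=\int_0^h(u^2-\mathbb T_{11})\,dy,\qquad E=\int_0^h\Big(u\big(\tfrac12|v|^2+gy\big)-(\mathbb Tv)_1\Big)dy .
$$
Integrating the equations over a section gives
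$$
S_x=h\mathsf f,\qquad E_x=\mathsf f-\frac\nu2\int_0^h|\mathbb Dv|^2\,dy.\tag{2.1}
$$
A uniform stream of depth $a$ has $S_a=1/a+ga^2/2$ and $E_a=1/(2a^2)+ga$. The relations (1.2) follow from $S_1=S_H$ and the resulting value of $E_1-E_H$. We write $S_*=S_1=S_H$, so that $\Phi(h)=h(S_*-S_h)$.

**Lemma 2.1 (Exact identities).** *Let $\tilde u=u-1/h$ and $G=\int_0^hy\big(uw-\nu(u_y+w_x)\big)dy$. Then*
$$
S=S_h+\int_0^h(\tilde u^2-w^2)\,dy+4\nu w|_{y=h}+G_x,\tag{2.2}
$$
$$
E=E_h+\frac{S-S_h}h+\int_0^h\Big(\tfrac12u(\tilde u^2+w^2)+\tilde u(p+gy-2\nu u_x)-\nu(u_y+w_x)w\Big)dy.\tag{2.3}
$$

*Proof.* Let $\mathbb M=v\otimes v-\mathbb T$. Multiply the vertical momentum equation $\partial_x\mathbb M_{12}+\partial_y\mathbb M_{22}=-g$ by $y$ and integrate over a section. The boundary terms vanish, so $\int\mathbb M_{22}\,dy=gh^2/2+G_x$. Since $\mathbb M_{11}-\mathbb M_{22}=u^2-w^2+4\nu w_y$, we obtain (2.2). For (2.3), substitute $u=1/h+\tilde u$ in $E-S/h$ and use $\int\tilde u\,dy=0$. ∎

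### 2.2. Streamline coordinates

Let $\omega=w_x-u_y$. On the surface, let $q$ be the tangential velocity and $\partial_{\mathsf t}$ the arclength derivative. The tangential stress vanishes exactly when $\omega$ equals $2q$ times the curvature. The normal stress vanishes exactly when $p=-2\nu\partial_{\mathsf t}q$. The momentum equation reads
$$
\nabla\big(p+gy+\tfrac12|v|^2\big)+\omega v^\perp=\nu\nabla^\perp\omega+\mathsf fe_1 .
$$
Taking its curl and its tangential component on the surface gives
$$
v\cdot\nabla\omega=\nu\Delta\omega,\qquad\omega|_{y=0}=0,\tag{2.4}
$$
$$
\omega=\frac{2uh''}{1+h'^2},\qquad\frac d{dx}\Big(\frac{q^2}2+gh-2\nu\partial_{\mathsf t}q\Big)+\nu(\omega_y-h'\omega_x)=\mathsf f\quad\text{on }y=h.\tag{2.5}
$$
Conversely, suppose $v$ is solenoidal, tangent to both boundaries, and satisfies (2.4) and (2.5). Then (2.4) determines $p$ up to a constant, and (2.5) lets us choose the constant so that the surface is free of stress.

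We use the coordinates of von Mises and Dubreil-Jacotin. Let $y=Y(x,s)$ be the streamline below which the flux is $s\in[0,1]$. In the variables $(x,s)$,
$$
v=\frac{(1,Y_x)}{Y_s},\qquad v\cdot\nabla=u\partial_x,\qquad\omega=w_x-\tfrac12\partial_s|v|^2 .
$$
Define the local length $\ell=2\int_0^1Y\,ds$ and a new variable $\xi$ by $d\xi=dx/\ell$. The unknown is $W=(\theta,Z,\Omega)$, where
$$
\theta=\ell_\xi/\ell,\qquad Y=\ell z=\ell(s+Z),\qquad\omega=\ell^{-2}\Omega .
$$
It satisfies $Z=\Omega=0$ at $s=0$, and $\int_0^1Z\,ds=0$. Put
$$
\alpha=z_s,\quad\beta=\theta z+Z_\xi,\quad(U,V)=\frac{(1,\beta)}\alpha,\quad J=\sqrt{1+\beta^2},\quad\mathsf q=UJ,
$$
$$
Q_1=\alpha(\partial_\xi-2\theta)\Omega-\beta\Omega_s,\qquad Q_2=-\beta(\partial_\xi-2\theta)\Omega+J^2\Omega_s/\alpha .
$$
Then $\ell v=(U,V)$, $Y_x=\beta$, and $h=\ell z|_{s=1}$. By the chain rule and $\mathsf f=S_x/h$, the problem becomes
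$$
\begin{cases}
(\partial_\xi-\theta)V-\tfrac12\partial_s(U^2+V^2)=\Omega&\text{in }\Sigma,\\
(\partial_\xi-2\theta)\Omega=\nu\big((\partial_\xi-2\theta)Q_1+\partial_sQ_2\big)&\text{in }\Sigma,\\
\Omega=2U\beta_\xi/J^2&\text{on }s=1,\\
(\partial_\xi-2\theta)\big(\tfrac12\mathsf q^2-2\nu J^{-1}(\partial_\xi-\theta)\mathsf q\big)+g\ell^3\beta+\nu Q_2=\ell S_\xi/z&\text{on }s=1.
\end{cases}\tag{2.6}
$$
Apart from the force, $\ell$ appears only through $g\ell^3$. We multiply the second and fourth equations by $\nu_0$ and linearize at $W=0$, $g\ell^3=1$. This gives
$$
\mathcal LW=\mathcal N(W)+\big(-b\beta+\nu_0\ell S_\xi/z\big)\mathbf e_4,\qquad b=\nu_0(g\ell^3-1).\tag{2.7}
$$
Here $\mathbf e_4=(0,0,0,1)$, the map $\mathcal N$ vanishes to second order at zero, and, with $\Gamma=\theta s+Z_\xi$,
$$
\mathcal LW=\big(\Gamma_\xi+Z_{ss}-\Omega,\ \ \nu_0\Omega_\xi-\nu_1\Delta\Omega,\ \ \Omega-2\Gamma_\xi,\ \ \nu_0(\Gamma-\Gamma_s)+\nu_1(2\Gamma_{s\xi}+\Omega_s)\big).
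$$
We regard all four components as functions on $\Sigma$, but the last two are equated only on $s=1$.

### 2.3. Function spaces

Let $\mathbf X$ be the space of $W$ satisfying the linear constraints above, and $\mathbf Y$ the space of right hand sides, with norms
$$
\|W\|_{\mathbf X}=\|\theta\|_{2,1}+\|Z\|_{2,2}+\|\Omega\|_{2,0}+\nu_1\big(\|\theta\|_{3,1}+\|Z\|_{3,2}+\|\Omega\|_{1,2}\big),
$$
$$
\|F\|_{\mathbf Y}=\|F_1\|_{2,0}+\|F_2\|_{1,0}+\|F_3\|_{1,1}+\|F_4\|_{1,1}+\nu_1\big(\|F_1\|_{3,0}+\|F_3\|_{2,1}\big).
$$
We write $\mathbf X(I)$ for the restriction to $\xi\in I$, and $\mathbf X_\sigma$ for the space with norm $\|e^{-\sigma\xi}W\|_{\mathbf X}$. The same notation applies to $\mathbf Y$. With $I_\xi=(\xi-1,\xi+1)$, define
$$
n(\xi)=\|W\|_{\mathbf X(I_\xi)},\qquad M=\sup n,\qquad r(\xi)=\|W-(\theta(\xi),0,0)\|_{\mathbf X(I_\xi)} .
$$
Thus $n\approx|\theta|+r$. The quantity $r$ measures the distance of $W$ from a flow of constant slope.

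**Lemma 2.2 (Mapping properties).** *The following hold uniformly in $\nu$.*

1. *On a ball of absolute radius in $\mathbf X(I_\xi)$, the map $\mathcal N$ is analytic with values in $\mathbf Y(I_\xi)$, and*
$$
\|\mathcal N(W)-\mathcal N(W')\|_{\mathbf Y(I_\xi)}\lesssim\big(\|W\|_{\mathbf X(I_\xi)}+\|W'\|_{\mathbf X(I_\xi)}\big)\|W-W'\|_{\mathbf X(I_\xi)} .
$$
*The same is true of $W\mapsto(\beta-\Gamma)\mathbf e_4$.*
2. *The first two components of $\mathcal L$ are bounded from $\mathbf X$ to $\mathbf Y$. For a cutoff $\varphi(\xi)$, the commutator $[\mathcal L,\varphi]W$ is bounded in $\mathbf Y$ by $C\|\varphi'\|_{C^5}$ times the $\mathbf X$ norm of $W$ near the support of $\varphi'$. This remains true if each first index $j$ in the $\mathbf X$ norm is lowered by one.*

*Proof.* We have $H^{1,1}\subset L^\infty$, $H^{0,1}\subset L^2_\xi L^\infty_s$, and $H^{1,0}\subset L^\infty_\xi L^2_s$. Leibniz's rule therefore gives $\|f_1f_2\|_{j,l}\lesssim\|f_1\|_{j,1}\|f_2\|_{j,l}$ for $1\le j\le3$ and $l\in\{0,1\}$. It follows that $\|f\|_{2,1}+\nu_1\|f\|_{3,1}$ is an algebra norm, uniformly in $\nu$.

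The functions $\theta,Z,\alpha-1,\beta,U-1,V,J^{\pm1}-1,\mathsf q-1$ lie in this algebra and depend analytically on $W$. This handles the first and third equations in (2.6).

Next, $\nu_1\Omega$ and $\nu_1\nabla\Omega$ lie in $H^{1,1}$, and hence so do $\nu_1Q_1$ and $\nu_1Q_2$. Also $\theta\Omega\in H^{1,0}$ and $\nu_1(\partial_\xi-\theta)\mathsf q\in H^{2,1}$. This handles the second and fourth equations.

The second item is read off from the formula for $\mathcal L$, since each term of the commutator contains one fewer $\xi$ derivative of $W$. ∎

## 3. Linear analysis

### 3.1. The dispersion function

Write $\lambda=\sigma+ik$ and $\Lambda=(1+|\lambda|^2)^{1/2}$. Define $K$ by
$$
\lambda K(\lambda)=1-(1-2\nu\lambda)^2\lambda\cot\lambda+4\nu^2\lambda^2\,m\cot m,\qquad m^2=\lambda^2-\lambda/\nu .
$$
The equation $\lambda K=1-g$ is the analogue, for a layer on a frictionless bed, of Lamb's viscous dispersion relation [L, §349].

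**Lemma 3.1 (Uniform lower bound).** *There is an absolute $\gamma\in(0,1)$ such that, for $0\le\sigma\le\gamma$ and all $\nu>0$,*
$$
\operatorname{Re}K\gtrsim\nu\Lambda,\qquad|K|\gtrsim\nu\Lambda+|\lambda|/\Lambda .
$$

*Proof.* Let $D_j=\pi^2j^2-\lambda^2$. The expansion $m\cot m=1-2\sum_{j\ge1}m^2/(\pi^2j^2-m^2)$ gives $K=K_0+4\nu K_1$, where
$$
K_0=\frac1\lambda-\cot\lambda,\qquad K_1=\lambda\cot\lambda+2\lambda^2\sum_{j\ge1}\frac{\pi^2j^2}{D_j(D_j+\lambda/\nu)} .
$$
Both $D_j$ and $D_j+\lambda/\nu$ have real part at least $(1-\gamma^2)(\pi^2j^2+k^2)$. Moreover,
$$
2k^2\sum_{j\ge1}\frac{\pi^2j^2}{(\pi^2j^2+k^2)^2}=\frac12\Big(k\coth k-\frac{k^2}{\sinh^2k}\Big).
$$
So the second term of $K_1$ has modulus at most $(\frac12+C\gamma^2)k\coth k$. The first term is $k\coth k+O(\gamma)$. For small $\gamma$ we conclude that $\operatorname{Re}K_1\approx|K_1|\approx\Lambda$.

Next, the inequalities $\sinh^2k\ge k^2$ and $\tan\sigma\ge\sigma$ imply
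$$
\operatorname{Re}K_0=\frac\sigma{\sigma^2+k^2}-\frac{\sin\sigma\cos\sigma}{\sin^2\sigma+\sinh^2k}\ge0 .
$$
This proves the first bound.

Finally, $K_0=\lambda/3+O(\lambda^3)$ near zero, $|K_0(ik)|=|\coth k-1/k|$, and $K_0'$ is bounded in the strip. Hence $|K_0|\gtrsim|\lambda|/\Lambda$ for small $\gamma$. Combining $|K|\ge|K_0|-C\nu\Lambda$ with the first bound proves the second. ∎

### 3.2. Uniform estimates

Let $\mathcal L(\lambda)$ be obtained from $\mathcal L$ by replacing $\partial_\xi$ with $\lambda$. Put $\varpi=1+\nu_1\Lambda$ and
$$
|W|_\lambda=\varpi\big(\Lambda|\theta|+\Lambda^2\|Z\|+\|Z''\|+\|\Omega\|\big)+\nu_1\Lambda^{-1}\|\Omega''\|,
$$
$$
|F|_\lambda=\varpi\|F_1\|+\Lambda^{-1}\|F_2\|+\Lambda^{-1/2}\big(\varpi|F_3(1)|+|F_4(1)|\big).
$$
For $|\sigma|\le1$, Plancherel's theorem and the trace inequality show that the Laplace transforms satisfy
$$
\|W\|_{\mathbf X_\sigma}^2\approx\int\Lambda^4|\hat W|_\lambda^2\,dk,\qquad\int\Lambda^4|\hat F|_\lambda^2\,dk\lesssim\|F\|^2_{\mathbf Y_\sigma}.
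$$

**Proposition 3.2 (Solvability).** *The following hold.*

1. *If $0\le\sigma\le\gamma$ and $|\lambda|\ge\kappa>0$, then $\mathcal L(\lambda)W=F$ has a unique solution, and $|W|_\lambda\lesssim_\kappa|F|_\lambda$. In particular, $\mathcal L^{-1}:\mathbf Y_\gamma\to\mathbf X_\gamma$ exists and has norm $O(1)$.*
2. *Fix $\nu$ and $b_+>0$. There is $\gamma'>0$ such that $\mathcal LW+b_+\Gamma\mathbf e_4=F$ has a bounded solution operator from $\mathbf Y_\gamma\cap\mathbf Y_{-\gamma'}$ to $\mathbf X_\gamma\cap\mathbf X_{-\gamma'}$.*

*Proof.* In Steps 1 and 2, constants may depend on $\kappa$.

*Step 1: Dirichlet problems.* Set $\mathsf y=Z+\theta s/\lambda$, so that $\Gamma=\lambda\mathsf y$ and $\theta=2\lambda\int\mathsf y\,ds$. Then
$$
\Lambda|\theta|+\Lambda^2\|Z\|+\|Z''\|\approx\Lambda^2\|\mathsf y\|+\|\mathsf y''\| .
$$
If $t=\mathsf y(1)$ is prescribed, the first three equations are two successive Dirichlet problems, with $\Omega(0)=\mathsf y(0)=0$:
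$$
-\Omega''-m^2\Omega=F_2/\nu_1,\quad\Omega(1)=F_3(1)+2\lambda^2t;\qquad\mathsf y''+\lambda^2\mathsf y=\Omega+F_1,\quad\mathsf y(1)=t .
$$
For $\operatorname{Re}\zeta\ge-1$ and $f(0)=0$ we have the standard estimate
$$
(1+|\zeta|)\|f\|+\|f''\|\lesssim\|f''-\zeta f\|+(1+|\zeta|)^{3/4}|f(1)| .
$$
Both $\zeta=-\lambda^2$ and $\zeta=-m^2$ qualify. Furthermore $1+|m|^2\approx\Lambda\varpi/\nu_1\ge\Lambda^2$. It follows that $W=W^0+tW^1$, where
$$
|W^0|_\lambda\lesssim|F|_\lambda,\qquad|W^1|_\lambda\lesssim\varpi\Lambda^{3/2}.
$$

*Step 2: The fourth equation.* The homogeneous solution $W^1$ is
$$
\Omega=2\lambda^2\frac{\sin ms}{\sin m},\qquad\mathsf y=2\nu\lambda\frac{\sin ms}{\sin m}+(1-2\nu\lambda)\frac{\sin\lambda s}{\sin\lambda}.
$$
Substitution shows that the fourth component of $\mathcal L(\lambda)W^1$ at $s=1$ equals $\nu_0\lambda^2K$. By Lemma 3.1, its modulus is $\gtrsim\varpi\Lambda^2$. By the trace inequality, the fourth component of $\mathcal L(\lambda)W^0$ at $s=1$ is $O(\Lambda^{1/2}|W^0|_\lambda)$. So $t$ is uniquely determined, and $\varpi\Lambda^{3/2}|t|\lesssim|F|_\lambda$. This proves the first item.

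*Step 3: The second item.* Constants may now depend on $\nu$ and $b_+$. At $\lambda=0$ the system is triangular: we solve for $\Omega$, then for $Z$, and then for $\theta$ from $b_+\theta+\nu_1\Omega'(1)=F_4(1)$. A Neumann series gives invertibility for $|\lambda|\le\kappa$, with some $\kappa>0$.

For $|\lambda|\ge\kappa$ and $0\le\sigma\le\gamma$, repeat Steps 1 and 2 with $K$ replaced by $K+b_+/(\nu_0\lambda)$. The real part of this function is at least $\operatorname{Re}K\gtrsim\nu\Lambda$, which suffices for fixed $\nu$.

Another Neumann series extends the uniform bound from $\sigma=0$ to $-\gamma'\le\sigma\le0$. The inverse is analytic in $\lambda$, so the Paley–Wiener theorem completes the proof. ∎

## 4. A priori estimates

### 4.1. Admissible flows

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ for $\xi\le-1$ and $\chi=0$ for $\xi\ge0$. Throughout this section $\delta$ is small and $\tau\le\delta$. We take
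$$
S(\xi)=S_*-d\chi(\xi),\qquad0\le d\le2\eta^2/H^2 .
$$
This range contains $d=S_*-S_a=\Phi(a)/a$ for every $a\in[1,H]$.

A solution $(\ell,W)$ of (2.7), with $\ell_\xi=\theta\ell$, is *$\delta$-small* if $M\le\delta$ and $\sup|b|\le\delta$. By (2.1), its flow force differs from $S(\xi)$ by a constant. We call it *admissible* if this constant is zero. Note that if $\nu\le1$, then smallness implies $|\ell-1|+|h-1|\lesssim\delta$.

**Lemma 4.1 (Regularity and far field).** *The following hold if $\delta$ is below an absolute constant.*

1. *A $\delta$-small solution is smooth, and all derivatives of $W$ are bounded in terms of $\nu$ and $H$.*
2. *An admissible flow with $\inf\ell>0$ converges, with all derivatives, to the uniform stream of depth $1$ or $H$ as $\xi\to+\infty$. If $d=0$, the same is true as $\xi\to-\infty$.*

*Proof.* Let $W^t$ be the difference quotient of $W$ in $\xi$ with step $t$, and let $M^t<\infty$ be the supremum of its local norms. Since $b_\xi=3\theta(b+\nu_0)$, the function $b$ is $O(\delta)$ in $H^2(I_\xi)$. By Lemma 2.2, the difference quotient of the right side of (2.7) has local $\mathbf Y$ norms at most $C\delta M^t+C_{\nu,H}$.

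Multiply $W^t$ by a cutoff of unit size and apply Proposition 3.2. The commutator is bounded in terms of $W$ alone, by the second item of Lemma 2.2. Taking the supremum over the position of the cutoff gives $M^t\le C\delta M^t+C_{\nu,H}$. Thus $\partial_\xi W$ has bounded local norms.

The differentiated equations have the same top order part, so the argument iterates. The first two equations of (2.6) can be solved for $Z_{ss}$ and $\Omega_{ss}$, which gives the remaining derivatives.

For the second item, $E$ is bounded, so (2.1) shows that $\mathbb Dv$ is square integrable for $\xi>0$. Any limit of translates toward $+\infty$ therefore has $\mathbb Dv=0$ and is a uniform stream. Its flow force is $S_*$, so its depth is $1$ or $H$. The set of limits is connected, so it is a single stream. The argument at $-\infty$ is the same. ∎

We next evaluate the exact identities on admissible flows. Let
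$$
\mathcal P(h)=E_h+\frac{\Phi(h)}{h^2}-E_1=-\int_1^h\frac{\Phi(t)}{t^3}\,dt .
$$

**Lemma 4.2 (Reduced identities).** *An admissible flow satisfies*
$$
|h_x-\theta|\lesssim r,\qquad|G-\theta/3|+h|G_x|\lesssim(1+\nu)r,\tag{4.1}
$$
$$
\Phi(h)=4\nu h_x+hG_x+O(\nu r+n^2+dh),\tag{4.2}
$$
$$
E-E_1=\mathcal P(h)+\frac{S-S_*}h+\frac{\theta^2}{6h^2}+O\Big(\frac{(1+\nu)nr}{h^2}\Big).\tag{4.3}
$$

*Proof.* On each section, the Sobolev embeddings bound $\theta_\xi$, $Z$, $\nabla Z$, $\partial_\xi\nabla Z$, and $\nu_1\nabla\Omega$ in $L^\infty_s$ by $Cr$. They also bound $Z_{ss}$, $\Omega$, and their first $\xi$ derivatives in $L^2_s$ by $Cr$. Hence
$$
\beta=\theta s+O(r),\qquad V=\theta s+O(r),\qquad h/\ell=1+O(r),\qquad\ell\tilde u=O(r).
$$
The function $\Xi=\ell^2(u_y+w_x)=\Omega+2UU_s$ and its $\xi$ derivative are $O(r)$ in $L^2_s$. Since $G=\int_0^1z(V-\nu\alpha\Xi)\,ds$, we obtain (4.1). Multiplying (2.2) by $h$ then gives (4.2).

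In (2.3), the term $\frac12\int uw^2\,dy=\frac12\ell^{-2}\int V^2\,ds$ produces $\theta^2/(6h^2)$. For the pressure term, integrate by parts and use the vertical momentum equation:
$$
\int_0^h\tilde u(p+gy)\,dy=-\ell^{-2}\int_0^1\Big(s-\frac Yh\Big)\big(\nu Q_1-(\partial_\xi-\theta)V\big)\,ds .
$$
Here $s-Y/h=O(r)$, and the second factor is $O((1+\nu)n)$. Each remaining term of the integral in (2.3) contains a factor $\tilde u$ or $\Xi$. This proves (4.3). ∎

### 4.2. Small flows are long waves

The next result shows that $r$ is negligible compared with $n$, uniformly in the viscosity.

**Lemma 4.3 (Long wave estimate).** *For each $\varepsilon\in(0,1)$ there are $L\ge2$, $C_\varepsilon\ge1$, and $\delta_\varepsilon>0$, depending only on $\varepsilon$, with the following property. If the flow is admissible with $\delta\le\delta_\varepsilon$, and $n^*(\xi)=\sup_{|\xi'-\xi|\le L}n(\xi')$, then*
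$$
r\le\varepsilon n^*+C_\varepsilon\nu_0dh\quad\text{if }\nu\ge1,\qquad\qquad r\le\varepsilon M+C_\varepsilon d\quad\text{if }\nu\le1 .
$$

*Proof.* *Step 1: Removing high frequencies.* Fix $\xi_0$ and let $I=I_{\xi_0}$. Let $\varphi$ be a cutoff at scale $L$ that equals one on $I$ and is supported in $|\xi-\xi_0|\le L$. If $\delta L\le1$, then $\ell\approx h(\xi_0)$ on this support. By Lemma 2.2, with $n^*$ and $h$ evaluated at $\xi_0$,
$$
\|\mathcal L(\varphi W)\|_{\mathbf Y}\lesssim(\delta L^{1/2}+L^{-1/2})n^*+\nu_0dh .
$$
Split $\varphi W=W^{\mathrm{lo}}+W^{\mathrm{hi}}$ by a smooth Fourier cutoff in $\xi$ at frequency $\kappa<1$. Proposition 3.2 with $\sigma=0$ gives $\|W^{\mathrm{hi}}\|_{\mathbf X}\le C_\kappa\|\mathcal L(\varphi W)\|_{\mathbf Y}$.

The function $\partial_\xi W^{\mathrm{lo}}$ is the convolution of $\varphi W$ with a kernel of $L^1$ norm $O(\kappa)$. Hence $\|\partial_\xi W^{\mathrm{lo}}\|_{\mathbf X(I)}\lesssim\kappa n^*$. So $\bar W=W^{\mathrm{lo}}|_{\xi=\xi_0}$, which is independent of $\xi$, satisfies
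$$
\|W-\bar W\|_{\mathbf X(I)}\lesssim\mathcal E(\xi_0):=\big(\kappa+\delta+C_\kappa(\delta L^{1/2}+L^{-1/2})\big)n^*+C_\kappa\nu_0dh .
$$

*Step 2: Estimating $\bar Z$ and $\bar\Omega$.* Inserting $\bar W$ in the first two equations of (2.7) gives
$$
\|\bar Z''-\bar\Omega\|+\nu_1\|\bar\Omega''\|\lesssim\mathcal E(\xi_0).
$$
Every term of $\beta_\xi$ contains a $\xi$ derivative of $W$. The third equation of (2.6) therefore gives $|\Omega(\xi_0,1)|\lesssim\mathcal E(\xi_0)$.

If $\nu\ge1$, then $\nu_1\ge1/2$, and these bounds yield $\|\bar\Omega\|_{H^2}\lesssim\mathcal E(\xi_0)$.

If $\nu\le1$, we apply the maximum principle to (2.4). It is valid because $\omega$ is bounded and the domain has bounded width. Since $\ell\approx1$, we get $\sup|\Omega|\lesssim\sup\mathcal E$, and hence $\|\bar\Omega\|\lesssim\sup\mathcal E$.

In both cases $\|\bar Z\|_{H^2}\lesssim\|\bar Z''\|$, because $\bar Z(0)=\int\bar Z\,ds=0$. Thus $r(\xi_0)\lesssim\mathcal E(\xi_0)$ in the first case, and $r(\xi_0)\lesssim\sup\mathcal E$ in the second. To finish, choose $\kappa$, then $L$, and then $\delta_\varepsilon$. ∎

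### 4.3. Trapping

**Proposition 4.4 (Trapping).** *Let $\delta$ be below an absolute constant, and let $\tau$ be sufficiently small in terms of $\delta$. Consider an admissible flow with $d=S_*-S_a$, where $a\in[1,H]$. Suppose that $n\to0$ as $\xi\to\pm\infty$, that $h(-\infty)=a$, and that $h(+\infty)=H$. Then*
$$
M+\sup|b|\lesssim\tau,\qquad|h-1|\lesssim\eta,\qquad h\gtrsim1.\tag{4.4}
$$
*If $\nu\le1$, then also $M\lesssim\eta^{3/2}$.*

*Proof.* We use Lemma 4.3 with a small $\varepsilon$, and take $\delta\le\varepsilon$ with $\delta L$ small.

*Step 1: The case $\nu\ge1$.* Let $\psi=|\Phi(h)|+C_\varepsilon dh$. From $n\lesssim|\theta|+r$, (4.1), (4.2), and Lemma 4.3,
$$
\nu n\lesssim\psi+\varepsilon\nu n^* .
$$
For a bounded function $f\ge0$, let $f^\sharp(\xi)=\sup_{\xi'}2^{-|\xi-\xi'|/L}f(\xi')$. Since $(n^*)^\sharp\le2n^\sharp$, we obtain $\nu n^\sharp\lesssim\psi^\sharp$ for small $\varepsilon$.

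We claim that $\psi^\sharp\le2\psi$. We have $|h_\xi|\lesssim hn$ and $h\Phi'(h)=\Phi(h)+1-gh^3$. Admissibility gives $|1-gh^3|\lesssim\delta\nu$. Hence
$$
|\psi_\xi|\lesssim\delta(\psi+\nu n)\lesssim\delta\psi^\sharp .
$$
Integrating yields $\psi(\xi')\le\psi(\xi)+C\delta L\,2^{|\xi-\xi'|/L}\psi^\sharp(\xi)$, and the claim follows.

Thus $\nu n^*\lesssim\psi$. Returning to (4.2), we find
$$
|4\nu h_x-\Phi(h)|\lesssim\varepsilon|\Phi(h)|+C_\varepsilon dh.\tag{4.5}
$$
Now fix $\varepsilon$ small. At a critical point of $h$, (4.5) gives $|\Phi(h)|\lesssim dh$, and therefore
$$
|h-1|\,|h-H|\lesssim h\eta^2/H .
$$
If $h>H$ at this point, then $(h-1)/h\ge\eta/H$, so $h-H\lesssim\eta$. If $h<1$, then $H-h\ge\eta$, so $1-h\lesssim h\eta/H$.

The limits of $h$ lie in $[1,H]$. Applying these bounds at the global extrema therefore gives $|h-1|\lesssim\eta$ and $h\gtrsim1$ everywhere. Consequently $\nu M\lesssim\sup\psi\lesssim\eta^2/H\le\eta$.

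*Step 2: The case $\nu\le1$.* Let $A=\sup|h-1|$, so that $\eta\le A\lesssim\delta$. Since $d\le2\eta^2$, for small $\eta$ Lemma 4.3 gives
$$
r\le\varepsilon(M+A^{3/2}).
$$
By (2.1), the function $E-E_1-(S-S_*)$ is the sum of a nonincreasing function and $\int_{-\infty}^\xi(1/h-1)S_\xi$. This integral is $O(\eta^2A)$. By (4.3), the limits of the function at $\pm\infty$ are $O(\eta^3)$. So the function is $O(\eta^2A)$ everywhere.

Moreover,
$$
\mathcal P(h)=\tfrac12(h-1)^3-\tfrac34\eta(h-1)^2+O(A^4).\tag{4.6}
$$
Substituting in (4.3), we find at every point that
$$
\Big|\frac{\theta^2}{6h^2}+\frac{(h-1)^3}2\Big|\lesssim\eta A^2+A^4+\varepsilon(M^2+A^3).
$$
Since $n\lesssim|\theta|+r$, this implies $M^2\lesssim A^3$ for small $\varepsilon$.

If $A>\eta$, then $A$ is attained at a critical point of $h$, where $|\theta|\lesssim r$. At that point the last display gives $A^3\lesssim\eta A^2+(\delta+\varepsilon)A^3$. Hence $A\lesssim\eta$ and $M\lesssim\eta^{3/2}$.

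*Step 3: The bound on $b$.* If $\eta\ge1$, then $g\ell^3\lesssim H\lesssim\eta$. If $\eta\le1$, then $|g-1|+|\ell-1|\lesssim\eta+M\lesssim\eta$. In both cases $|b|\lesssim\nu_0\eta=\tau$. ∎

## 5. Analysis of bore waves

We now fix a small absolute $\delta$. We assume $\tau\le c_0$, with $c_0$ so small that (4.4) gives $M+\sup|b|\le\delta/2$.

### 5.1. Existence

**Proposition 5.1 (Existence of a connection).** *There is an admissible flow with $d=0$ that converges to the stream of depth $1$ at $-\infty$ and to the stream of depth $H$ at $+\infty$.*

*Proof.* *Step 1: The truncated problem.* Let $\{\varphi_j\}_{j\in\mathbb Z}$ be a smooth partition of unity by integer translates, with $\varphi_j$ supported in $I_j$. Let $\zeta$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
$$
W^\flat=\sum_j\zeta(n(j)/\delta)\varphi_jW .
$$
The local norms of $W^\flat$ are $O(\delta)$, and $W^\flat=W$ when $M\le\delta$. The map $W\mapsto W^\flat$ is Lipschitz on $\mathbf X_\gamma$ with an absolute constant.

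Take $\vartheta\in C_c^\infty(-2,2)$ with $\vartheta(t)=t$ on $[-1,1]$. Let $b(\rho)=\nu_0(ge^{3\rho}-1)$ and $B(\rho)=\delta\vartheta(b(\rho)/\delta)$. Then $|B^{(j)}|\lesssim_j\delta^{1-j}$. For $a>0$ define
$$
\rho=\log a+\int_{-\infty}^\xi\theta^\flat,\qquad\mathcal R(a,W)=\mathcal N(W^\flat)-B(\rho)\beta^\flat\mathbf e_4,
$$
where $\beta^\flat$ and $z^\flat$ denote $\beta$ and $z$ computed from $W^\flat$.

Since $\rho'$ and $\rho''$ are $O(\delta)$, the function $B(\rho)$ is $O(\delta)$ in $H^2(I_\xi)$. It depends on $\rho$ in that norm with an absolute Lipschitz constant. Integration from $-\infty$ is bounded in norms with weight $e^{-\gamma\xi}$. By Lemma 2.2, the map $\mathcal R(a,\cdot):\mathbf X_\gamma\to\mathbf Y_\gamma$ therefore has Lipschitz constant $O(\delta)$. Proposition 3.2 now shows that
$$
\mathcal LW=\mathcal R(a,W)+F\tag{5.1}
$$
has exactly one solution in $\mathbf X_\gamma$ for each $F\in\mathbf Y_\gamma$.

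For $a\in[1,H]$, put $d=S_*-S_a$ and take $F=\nu_0e^\rho(S_\xi/z^\flat)\mathbf e_4$. This term is supported in $[-1,0]$. On the unit ball of $\mathbf X_\gamma$, its size and Lipschitz constant are $O(\nu_0ad)=O(\tau)$. The contraction principle gives a solution $W_a\in\mathbf X_\gamma$ that depends continuously on $a$.

If $W_a$ satisfies $M\le\delta$ and $|b(\rho)|\le\delta$, then it solves (2.7) with $\ell=e^\rho$. It is then admissible, because its flow force tends to $S_a$ at $-\infty$. Define
$$
\mathcal I=\{a\in[1,H]:\ W_a\text{ is admissible and }\ell\to H\text{ as }\xi\to+\infty\}.
$$
Since $W_1=W_H=0$, we have $H\in\mathcal I$ and $1\notin\mathcal I$. Lemma 4.1 and Proposition 4.4 show that (4.4) holds for every $a\in\mathcal I$.

*Step 2: The downstream stream is stable.* In this step constants may depend on $\nu$ and $H$. Let $b_+=b(\log H)$. By (1.2),
$$
b_+=\nu_0\frac{(2H+1)(H-1)}{H+1}\in(0,\delta/2].
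$$
Without the truncation, (5.1) can be written
$$
\mathcal LW+b_+\Gamma\mathbf e_4=\mathcal N(W)-\big(b(\rho)\beta-b_+\Gamma\big)\mathbf e_4+F .
$$
The norm of $\mathbf X_\gamma\cap\mathbf X_{-\gamma'}$ controls both $M$ and $\|\theta\|_{L^1}$. Suppose that $a$ is near $H$ and that $F$ is small and supported in $[0,1]$. The second item of Proposition 3.2 and the contraction principle then give a small solution in this space.

The truncation is inactive on this solution, so it is the unique solution of (5.1) in $\mathbf X_\gamma$. We conclude that, for such $a$ and $F$, the solution of (5.1) satisfies $M\le\delta$ and $|b|\le\delta$, decays at $+\infty$, and has $e^\rho$ converging to a limit near $H$. The same holds after any integer translation, with the same smallness thresholds.

*Step 3: $\mathcal I$ is open in $[1,H]$.* Let $a_0\in\mathcal I$. Choose an integer $T\ge1$ such that $W_{a_0}$ is very small, and $\ell$ is very close to $H$, on $[T-1,T+2]$. For $a$ near $a_0$, continuity in $\mathbf X_\gamma$ shows that $W=W_a$ has the same properties. It also shows that $n\le\delta$ and $|b|\le\delta$ for $\xi\le T+2$.

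Let $\varphi$ be smooth, zero for $\xi\le T$, and one for $\xi\ge T+1$. Set $\tilde W=\varphi W$. Then $\tilde W^\flat=W^\flat$ for $\xi\ge T+1$. Choose $\tilde a$, which is close to $H$, so that the two functions $\rho$ also agree there. Then $\tilde W$ solves (5.1) with parameter $\tilde a$ and
$$
F=[\mathcal L,\varphi]W+\varphi\mathcal R(a,W)-\mathcal R(\tilde a,\tilde W).
$$
This source is supported in $[T,T+1]$, and it is small by Lemma 2.2.

By Step 2, $W_a$ is admissible on the whole line and converges to a uniform stream of depth near $H$. That stream has flow force $S_*$, so its depth is $H$. Hence $a\in\mathcal I$.

*Step 4: Shooting.* Let $a_*=\inf\mathcal I$. By Step 3 and the fact that $1\notin\mathcal I$, we have $a_*\notin\mathcal I$. Choose $a_j\in\mathcal I$ with $a_j\to a_*$.

The bounds (4.4) pass to the limit, so $W_{a_*}$ is admissible with $\inf\ell>0$. By Lemma 4.1 it converges at $+\infty$ to depth $1$ or $H$. The depth must be $1$, since $a_*\notin\mathcal I$. Its energy flux is therefore at least $E_1$ for all $\xi\ge0$.

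Let $\bar E=(E_1+E_H)/2$, and recall that $E_H<\bar E<E_1$. At any fixed $\xi\ge0$, the energy flux of $W_{a_j}$ exceeds $\bar E$ for large $j$. For each $j$, it decreases on $[0,\infty)$ to $E_H$. So it equals $\bar E$ at points $\xi_j\to\infty$.

Translate by $\xi_j$ and pass to a subsequential limit, using Lemma 4.1. The force disappears to $-\infty$. The limit is an admissible flow with $d=0$, $\inf\ell>0$, and $E(0)=\bar E$. By Lemma 4.1, it converges at each end to depth $1$ or $H$. Since $E$ is nonincreasing, the depth is $1$ at $-\infty$ and $H$ at $+\infty$. ∎

These bores satisfy (4.4), so they are admissible with $\delta$ replaced by $C\tau$. As $\tau\to0$, we may therefore apply Lemma 4.3 and (4.5) with $\varepsilon\to0$.

### 5.2. Limits of bores

**Lemma 5.2 (KdV–Burgers limits).** *Consider bores with $\eta\to0$ and $\nu/\sqrt\eta\to\mu\in[0,\infty)$, translated arbitrarily. Along a subsequence, $f_\eta(X)=\eta^{-1}(h(X/\sqrt\eta)-1)$ converges in $C^1_{\mathrm{loc}}$ to a bounded solution $f$ of the differential equation in (1.3). Moreover, locally uniformly in $X$,*
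$$
\eta^{-3}(E-E_1)\to\mathsf e(f):=\tfrac16f'^2+\tfrac12f^3-\tfrac34f^2 .
$$

*Proof.* We have $|h-1|\lesssim\eta$, $M\lesssim\eta^{3/2}$, and $\sup r=o(\eta^{3/2})$. So $f_\eta$ and $f_\eta'$ are bounded. Let $G_\eta(X)=\eta^{-3/2}G(X/\sqrt\eta)$. By (4.1) and (4.2), uniformly on $\mathbb R$,
$$
G_\eta=\tfrac13f_\eta'+o(1),\qquad G_\eta'=\tfrac32f_\eta(1-f_\eta)-4\mu f_\eta'+o(1).
$$
The Arzelà–Ascoli theorem, applied to $(f_\eta,G_\eta)$, gives the first claim. The second follows from (4.3) and (4.6). ∎

We next fix a small $\eta$ and let $\nu\to0$.

**Lemma 5.3 (Euler limits).** *The following hold for small fixed $\eta$.*

1. *Any sequence of translated bores with $\nu\to0$ has a subsequence along which $(Y,\nabla Y)$ converges locally uniformly in $(x,s)$, $h$ converges in $C^2_{\mathrm{loc}}$, and $\omega$ converges weakly-$*$ in $L^\infty$. For some constant $R$, the limit satisfies*
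$$
\partial_x\frac{Y_x}{Y_s}-\partial_s\frac{1+Y_x^2}{2Y_s^2}=\omega(s),\qquad\Big(\frac{1+Y_x^2}{2Y_s^2}+gY\Big)\Big|_{s=1}=R,\tag{5.2}
$$
*and it satisfies (2.2) with $\nu=0$ and $S=S_*$.*
2. *If such a limit has $h\le1+\eta/4$ on all of $\mathbb R$, then $Y_x=0$.*

*Proof.* By (4.4), $\nabla Y$ is bounded in $H^{2,1}$ on unit intervals, uniformly in $\nu$ and in the position of the interval. By the trace theorem, $h''$ is bounded in $H^{3/2}$ in the same sense. By (2.5) and the maximum principle, $\omega$ is bounded. This gives the compactness.

The function $\nu\Omega$ is bounded in $H^2_{\mathrm{loc}}$ and tends to zero uniformly. By interpolation it tends to zero in $H^{7/4}_{\mathrm{loc}}$. Hence $\nu Q_1$, $\nu Q_2$, and their traces tend to zero in $L^2_{\mathrm{loc}}$. The second and fourth equations of (2.6) thus become $\partial_x\omega=0$ and Bernoulli's law, which proves (5.2). The identity (2.2) passes to the limit in distributions.

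For the second item, let $\phi=Y_x$, which vanishes at $s=0$. Differentiating the weak form of (5.2) in $x$ gives, for test functions $\varphi$ vanishing at $s=0$,
$$
\iint\mathbf A\nabla\phi\cdot\nabla\varphi=g\int_{s=1}\phi\varphi,\qquad\mathbf A\nabla\phi\cdot\nabla\phi=\frac1{Y_s}\Big(\phi_x-\frac{Y_x}{Y_s}\phi_s\Big)^2+\frac{\phi_s^2}{Y_s^3}.
$$
Here $\mathbf A$ is symmetric, bounded, and uniformly positive.

We have $g=1-\frac32\eta+O(\eta^2)$ and $Y_s=h(1+O(\eta^{3/2}))$. The hypothesis therefore implies $g\int_0^1Y_s^3\,ds\le1-\eta/2$. By the Cauchy–Schwarz inequality,
$$
g\phi(x,1)^2\le(1-\eta/2)\int_0^1\mathbf A\nabla\phi\cdot\nabla\phi\,ds .
$$
Take $\varphi=e^{-t|x|}\phi$ and use Poincaré's inequality in $s$. We get
$$
\eta\iint e^{-t|x|}|\nabla\phi|^2\lesssim t\iint e^{-t|x|}|\nabla\phi|^2<\infty .
$$
For small $t$ this forces $\phi=0$. ∎

To identify the limit we use the following result of Kozlov and Kuznetsov [KK]; see also [KKL]. Consider steady irrotational gravity waves with unit flux, Bernoulli constant $R$, and $|h'|\le1$. There is $\mathsf r_*>1$ such that, if $1<2R/(3g^{2/3})\le\mathsf r_*$, then every nonconstant wave is either a periodic Stokes wave or a solitary wave. The solitary wave is unique up to translation, and it is symmetric and strictly monotone on each side of its crest.

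### 5.3. Conclusions

*Proof of Theorem 2.* Take the flow of Proposition 5.1. Since $\ell$ is bounded above and below, $\xi\mapsto x$ is a diffeomorphism of $\mathbb R$. Section 2.2 and Lemma 4.1 show that the flow is a bore solution of (1.1). The estimates follow from (4.4). ∎

*Proof of Theorem 3.* *First item.* With $d=0$, estimate (4.5) says that $4\nu h'=(1+O(\varepsilon))\Phi(h)$. By Gronwall's inequality, the nonconstant function $h$ never takes the value $1$ or $H$. Its limits then force $1<h<H$, so $h'>0$. As noted after Proposition 5.1, we may let $\varepsilon\to0$ as $\eta/\nu\to0$.

*Second item.* Translate so that $E-E_1=-\eta^3/8$ at $x=0$. Any limit $f$ from Lemma 5.2 is bounded, with $\mathsf e(f)=-1/8$ at zero and $\mathsf e(f)'=-4\mu f'^2$. It therefore connects the saddle $0$ to the sink $1$. The branch of the unstable manifold of $0$ that enters $f<0$ is unbounded. So $f$ is unique, and the whole family converges locally uniformly.

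Now $E$ is monotone, and $\eta^{-3}(E_H-E_1)\to-1/4$. Hence any limit of translates by $X_j\to+\infty$ has $\mathsf e\equiv-1/4$ and is the constant $1$. Similarly, any limit of translates by $X_j\to-\infty$ is the constant $0$. The convergence is therefore uniform on $\mathbb R$.

*Third item.* Let $\mathcal J$ be the interval of $x$ on which $\eta^{-3}(E-E_1)\in[-1/6,-1/12]$. By (2.1), $|E_x|\lesssim\nu M^2\lesssim\nu\eta^3$. Hence $|\mathcal J|\gtrsim1/\nu$.

When $\mu=0$, the bounded solutions of the differential equation in (1.3) with $\mathsf e\in[-1/6,-1/12]$ are periodic, with periods at most an absolute constant $T_0$. Since
$$
\mathsf e+\tfrac14=\tfrac16f'^2+\tfrac34(f-1)^2+\tfrac12(f-1)^3,
$$
each of them has maximum above $5/4$ and minimum below $3/4$.

We claim the following when $\eta$ and $\nu/\sqrt\eta$ are small. Every interval of length $2T_0/\sqrt\eta$ that starts in $\mathcal J$ contains a point with $h>H+\eta/4$, followed by a point with $h<H-\eta/4$. Indeed, a sequence of counterexamples would contradict Lemma 5.2 with $\mu=0$. There are $\gtrsim\sqrt\eta/\nu$ disjoint intervals of this kind, which proves the item.

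*Fourth item.* Take a sequence $\nu\to0$ that converges as in Lemma 5.3. With the stated normalization, $h\le1+\eta/4$ for $x\le0$. The second item of that lemma implies
$$
\lim_{T\to\infty}\ \limsup_{\nu\to0}\ \sup_{x\le-T}|h''|=0.\tag{5.3}
$$
Otherwise, translates toward $-\infty$ would have a nonconstant limit with $h\le1+\eta/4$ everywhere.

For small $\nu$ we have $(v\cdot\nabla-\nu\Delta)e^x=(u-\nu)e^x\ge0$. The maximum principle on $\{x<-T\}$ and (2.5) then give
$$
|\omega|\lesssim\sup_{x\le-T}|h''|+e^{x+T}.
$$
The limiting vorticity depends only on $s$. Letting $\nu\to0$, then $x\to-\infty$, and then $T\to\infty$, we see from (5.3) that it vanishes. So the limit is an irrotational steady water wave.

Any limit of translates of this wave toward $-\infty$ is independent of $x$, by the second item of Lemma 5.3. Being irrotational, it is a uniform stream. Its flow force is $S_*$ and its depth is at most $1+\eta/4$, so its depth is $1$. Hence the wave satisfies $h(-\infty)=1$ and $R=1/2+g$.

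Since $h(0)=1+\eta/4$, the wave is neither constant nor periodic. For small $\eta$ we have $|h'|\le1$, and $2R/(3g^{2/3})$ is slightly larger than one. By [KK], the wave is the solitary wave. The normalization fixes its translate, so the whole family converges. ∎

*Proof of Proposition 4.* A limiting parallel flow satisfies $u_{yy}=0$ and $u_y(h)=0$. The condition at the bed then gives $u\equiv u_b$. The flux $u_bh$ is the same at both ends, so distinct depths force $u_b=0$.

Thus $E\to0$ at both ends. The energy identity (2.1) holds with the additional term $-\mathsf a\,u(x,0)^2$, which is absent for no slip. Hence $\mathbb Dv=0$, and therefore $v=0$. The pressure is then $g(h-y)$ and is independent of $x$. So $h$ is constant, a contradiction. ∎
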